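# Geometric modular conjugations imply modular covariance, but nuclearity does not

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a translation covariant local net with positive energy in at least three spacetime dimensions. We prove that if the modular conjugations of wedges act as reflections, then the modular groups act as Lorentz boosts. This is the converse of the Guido–Longo PCT theorem, and it needs no assumption of Lorentz covariance, fields or particles. We also show that the hypothesis cannot be replaced by the usual phase space conditions. We construct a Poincaré covariant four-dimensional net with the Reeh–Schlieder property, energy nuclearity and the split property which violates wedge duality and has no PCT operator.

## 1. Problem and results

A *vacuum net* is an isotonous, local net $O\mapsto\mathcal A(O)$ of von Neumann algebras indexed by double cones, together with:

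- a continuous unitary representation $T(x)=e^{iP\cdot x}$ of the translations, acting covariantly, with spectrum in $\overline V_+$;
- an invariant unit vector $\Omega$, cyclic for each wedge algebra $\mathcal A(W)=\bigvee_{\overline O\subset W}\mathcal A(O)$.

Let $J_W,\Delta_W$ be the modular objects of $(\mathcal A(W),\Omega)$. Let $j_W$ be the reflection in the edge of $W$, and $\Lambda_W(s)$ the boosts preserving $W$. We compare two properties, each required for all wedges $W,W_1$:

$$\textbf{(J)}\qquad J_W\mathcal A(W_1)J_W=\mathcal A(j_WW_1),$$

$$\mathbf{(\Delta)}\qquad \Delta_W^{it}\mathcal A(W_1)\Delta_W^{-it}=\mathcal A(\Lambda_W(-2\pi t)W_1).$$

They are called modular P$_1$CT symmetry and modular covariance. Each implies wedge duality, $\mathcal A(W')=\mathcal A(W)'$. For (Δ), see [GL, Prop. 2.5].

### Previous results

Both properties hold for finite-component Wightman fields [BiW], for conformal nets [BGL], and for asymptotically complete theories with suitable particle content [Mu, DM]. Representation-theoretic sufficient conditions appear in [Mo, MNO].

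Guido and Longo [GL] proved (Δ) ⇒ (J), given cyclicity for spacelike cones. The converse was known under the modular stability condition, which assumes that the $\Delta_W^{it}$ are products of modular conjugations [BDFS]. It was also known for a class of generalized free fields [GY]. Kuckert [Ku] treats the two properties separately and allows that (J) may hold without (Δ).

Davidson's preprint [Da] announces the equivalence under hypotheses that omit the spectrum condition. In that generality it is false. If $\mathcal A$ is the free scalar net, then $\mathcal A(W)\otimes\mathcal A(-W)$ satisfies (J), but its modular groups boost the two factors in opposite directions. An example in [BDFS, §5.3] satisfies (J) and the spectrum condition and still violates (Δ). Its wedge algebras are not generated by local algebras.

Guido and Longo proposed the split property as a hypothesis from which modular covariance should follow [GL, Introduction]. Borchers and Yngvason [BY] asked whether Poincaré covariance, the spectrum condition and nuclearity imply the PCT theorem. Earlier counterexamples to these conclusions lack Lorentz covariance [Yn], positive energy or local generation [BDFS], locality [MN], or the split property [OT].

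### New results

**Theorem A.** *Consider a vacuum net in spacetime dimension at least 3.*

1. *(J) implies (Δ). Moreover, each $\Delta_W^{it}$ is then a product of twelve modular conjugations of wedges. If the $J_W$ also act geometrically on double cone algebras, so do the $\Delta_W^{it}$.*
2. *Suppose instead that $T$ extends to a continuous covariant representation $U$ of $\mathcal P_+^\uparrow$ fixing $\Omega$, and that $J_WU(g)J_W=U(j_Wgj_W)$. Then $\Delta_W^{it}=U(\Lambda_W(-2\pi t))$.*

The examples above show that neither positive energy nor local generation can simply be dropped from part 1.

**Theorem B.** *There is a vacuum net on four-dimensional Minkowski space with the following properties.*

- **(a)** *It is Poincaré covariant, and $P^0\ge m>0$ on $\Omega^\perp$.*
- **(b)** *$\Omega$ is cyclic for every $\mathcal A(O)$.*
- **(c)** *For all $O$ and $\beta>0$, the map $\mathcal A(O)\ni Q\mapsto e^{-\beta P^0}Q\Omega$ has nuclear norm at most $\exp(C_O\beta^{-29})$. The inclusion $\mathcal A(O_1)\subset\mathcal A(O_2)$ is split whenever $\overline{O_1}\subset O_2$.*
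- **(d)** *Wedge duality fails. Hence (J) and (Δ) fail.*
- **(e)** *No antiunitary $\Theta$ satisfies $\Theta T(x)\Theta^{-1}=T(-x)$ and $\Theta\mathcal A(W)\Theta^{-1}=\mathcal A(-W)$ for all $x$ and $W$.*

For these axioms, Theorem B answers the questions of Guido–Longo and Borchers–Yngvason negatively. It does not decide the variants that also assume Haag duality, additivity under arbitrary coverings, or $\mathcal A(O)=\bigcap_{W\supset O}\mathcal A(W)$.

### Method

Theorem A starts from the key idea of Buchholz, Florig and Summers [BFS], which builds on [BS]. Products of modular conjugations of displaced wedges form one-parameter groups, and the inclusion structure of the net makes these groups continuous. We displace wedges by null rotations instead of translations.

The resulting groups are inverted by $J_W$, so reflection positivity applies to them. We deduce that their orbits through local vectors are entire after an energy cutoff. The boosts they generate are therefore periodic in imaginary rapidity. The modular group has the same periodicity, and this forces the two groups to coincide.

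## 2. Proof of Theorem A

### 2.1 Notation and standard facts

Choose coordinates with $W=\{x^1>|x^0|\}$, and drop the index $W$ from $J,\Delta,j,\Lambda$. Thus $\Lambda(s)$ multiplies $x^0\pm x^1$ by $e^{\pm s}$, and $j=\Lambda(\pm i\pi)$. Put $D(s)=\Delta^{-is/2\pi}$. Borchers' theorem [Bo] states

$$D(s)T(x)D(-s)=T(\Lambda(s)x),\qquad JT(x)J=T(jx).\tag{1}$$

Let $H(W_1)=\overline{\mathcal A(W_1)_{\rm sa}\Omega}$. For $\xi\in H(W)$, the function $D(s)\xi$ extends continuously to $0\le\operatorname{Im}s\le\pi$. The extension is holomorphic inside the strip, bounded by $\|\xi\|$, and satisfies $D(i\pi)\xi=J\xi$. By locality, the same holds for $\xi\in H(W')$ on $-\pi\le\operatorname{Im}s\le0$, with $D(-i\pi)\xi=J\xi$.

For compact $K$, put $H(K)=\bigcap_{W_1\supset K}H(W_1)$. Elements of these spaces are called *local vectors*. They form a total set, because $H(\overline O)\supset\mathcal A(O)_{\rm sa}\Omega$.

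A unitary $V$ *implements* a Lorentz transformation $g$ if $VH(W_1)=H(gW_1)$ and $VT(x)V^{-1}=T(gx)$ for all $W_1$ and $x$. Then $VH(K)=H(gK)$ and $VJ_{W_1}V^{-1}=J_{gW_1}$. In particular, a unitary implementing the identity commutes with every $J_{W_1}$.

The letter $E$ denotes a spectral projection of $P^0$ for a bounded interval. The operator $T(z)E$ is bounded and entire in the complex vector $z$.

Let $SL(2,\mathbb R)$ act on Minkowski space by $X\mapsto gXg^{\mathsf T}$, fixing the remaining coordinates. Here and below,

$$X=\begin{pmatrix}x^0+x^1&x^2\\x^2&x^0-x^1\end{pmatrix},\qquad n_+(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad n_-(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix}.$$

Then $jn_\pm(a)j=n_\pm(-a)$, and $\operatorname{diag}(e^{s/2},e^{-s/2})$ acts as $\Lambda(s)$.

Given unitaries $N_\pm(a)$ implementing $n_\pm(a)$, define for $z>0$

$$w(z)=N_+(z)N_-(-1/z)N_+(z),\qquad h(z)=w(z)w(1)^{-1},\qquad B(s)=h(e^{s/2}).\tag{2}$$

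Multiplying the matrices shows that $B(s)$ implements $\Lambda(s)$.

### 2.2 Null rotations and boosts from modular conjugations

**Lemma 1.** *Assume (J), and put $N_\pm(a)=J_{n_\pm(a/2)W}\,J$. These are continuous one-parameter groups implementing $n_\pm(a)$, and $JN_\pm(a)J=N_\pm(-a)$. The operators $B(s)$ also form a continuous one-parameter group.*

*Proof.* We first show that $g\mapsto J_{gW}$ is strongly continuous. Since $W$ is arbitrary, it suffices to let $g\to1$. Let $e_g$ and $f_g$ be the real-orthogonal projections onto $H(gW)$ and $iH(gW)$.

A compact subset of $W$ lies in $gW$ for $g$ near $1$. Hence $e_g\eta=\eta$ eventually, for $\eta$ in a dense subspace of $H(W)$. By wedge duality, the real-orthogonal complement of $H(gW)$ is $iH(gW')$. So $e_g\eta=0$ eventually, for $\eta$ in a dense subspace of the complement of $H(W)$. Thus $e_g\to e_1$ and $f_g\to f_1$ strongly.

By [RvD], $e_g-f_g=J_{gW}|e_g-f_g|$, and $|e_g-f_g|$ has dense range. It follows that $J_{gW}\to J$ strongly.

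By (J) and (1), $N_\pm(a)$ implements $n_\pm(a)$. Write $J_a=J_{n_\pm(a/2)W}$. Condition (J) and wedge duality give $J_aJ_bJ_a=J_{2a-b}$. Hence $J_{(k+1)a}J_{ka}=J_aJ_0$, and so $N_\pm(ka)=N_\pm(a)^k$ for all integers $k$. As in [BFS, Lemma 3.2], continuity yields the group law. Also $JN_\pm(a)J=J_0J_a=N_\pm(a)^{-1}$.

The last step is a computation of Steinberg type. Since $h(z)$ implements a boost preserving $W$, we have $h(z)N_\pm(a)h(z)^{-1}=N_\pm(z^{\pm2}a)$. Therefore

$$h(z)h(y)h(z)^{-1}=w(z^2y)w(z^2)^{-1}=h(z^2y)h(z^2)^{-1}.$$

The operator $h(z^k)h(z)^{-k}$ implements the identity, so it is central in the group generated by the modular conjugations. Thus $h(z^k)$ and $h(z^l)$ commute. By continuity, all the $h(z)$ commute. The displayed identity becomes $h(z^2y)=h(y)h(z^2)$. ∎

The main step is the following proposition. It does not assume (J).

**Proposition 2.** *In a vacuum net, let $N_\pm$ be continuous unitary groups implementing $n_\pm$, with $JN_\pm(a)J=N_\pm(-a)$. Suppose that $B$, defined by (2), is a one-parameter group. Then $B=D$.*

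Part 1 of Theorem A follows from this and Lemma 1, since $B(s)$ is a product of twelve modular conjugations whose reflections multiply to $\Lambda(s)$. Part 2 follows by taking $N_\pm(a)=U(n_\pm(a))$.

The rest of this section proves Proposition 2.

### 2.3 Two analytic continuations

**Lemma 3.** *For $\eta\in H(K)$, the function $ED(s)\eta$ extends to an entire function of period $2\pi i$. On each compact set it is bounded by $C\|\eta\|$, with $C$ independent of $\eta\in H(K)$. If $K+x\subset W$, the extension equals*

$$T(-\Lambda(s)x)E\,D(s)T(x)\eta\qquad(0\le\operatorname{Im}s\le\pi).\tag{3}$$

*Proof.* By (1), expression (3) equals $ED(s)\eta$ for real $s$. It is continuous on the strip and holomorphic inside, because $T(x)\eta\in H(W)$. At $s+i\pi$, with $s$ real, it equals

$$T(-\Lambda(s)jx)E\,D(s)JT(x)\eta=ED(s)J\eta.$$

Now choose $x'$ with $K+x'\subset W'$. The same formula with $x'$ gives an extension to $-\pi\le\operatorname{Im}s\le0$, whose value at $s-i\pi$ is again $ED(s)J\eta$. Morera's theorem gives the periodic entire extension. The bound follows from the two formulas. ∎

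The next lemma is a reflection positivity argument of the kind used for symmetric local semigroups [KL]. We use Widder's theorem [Wi]: if $f$ is continuous and real on $(-2R,2R)$, and $f(a+b)$ is a positive definite kernel on $(-R,R)$, then $f(t)=\int_{\mathbb R} e^{t\lambda}d\mu(\lambda)$ for a positive measure $\mu$.

**Lemma 4.** *Let $N=N_\pm$, and suppose $N(a)\xi\in H(W)$ for $|a|<R$. Then $\varphi(a)=\Delta^{1/4}N(a)\xi$ extends holomorphically to $|\operatorname{Re}a|<R$, with norm at most $\|\xi\|$.*

*Proof.* Since $\Delta^{1/2}=J$ on $H(W)$,

$$\langle\varphi(a),\varphi(b)\rangle=\langle N(a)\xi,JN(b)\xi\rangle=\langle N(a+b)\xi,J\xi\rangle=:f(a+b).$$

The function $f$ is real, because $f(2a)=\|\varphi(a)\|^2$. Let $\mu$ be its Widder measure. Then $e^{a\lambda}\mapsto\varphi(a)$ defines an isometry on the closed span of these exponentials in $L^2(\mu)$.

The map $z\mapsto e^{z\lambda}\in L^2(\mu)$ is holomorphic on $|\operatorname{Re}z|<R$. By the identity theorem it takes values in that span. Its squared norm is $f(2\operatorname{Re}z)\le\|\xi\|^2$. Composing with the isometry gives the extension. ∎

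### 2.4 Local vectors are entire at bounded energy

Lemma 4 gives analyticity in $a$ at rapidity $i\pi/2$. We transfer it to rapidity $0$ by Bernstein's method for separately analytic functions.

Let $F$ be a continuous vector-valued function on $[-L,L]^k$. Let $c_\nu$, $\nu\in\mathbb Z^k$, be the Fourier coefficients of $F(L\cos\theta_1,\dots,L\cos\theta_k)$. We use two elementary facts.

- **(F1)** Let $R>1$. Suppose $F$ extends holomorphically in the $i$-th variable to $|a_i|<LR$, with bound $C$ uniform in the other, real, variables. Then $\|c_\nu\|\le CR^{-|\nu_i|}$. To see this, shift the $\theta_i$ contour by $\pm i\log R$.
- **(F2)** Suppose $\|c_\nu\|\le C_RR^{-\max_i|\nu_i|}$ for every $R>1$. Then the Chebyshev series of $F$ converges to an entire extension. Its bounds on compact sets depend only on $L$ and the constants $C_R$.

**Lemma 5.** *For $\eta\in H(K)$, the function $a\mapsto EN_\pm(a)\eta$ extends to an entire function. On each compact set it is bounded by $C\|\eta\|$, with $C$ independent of $\eta\in H(K)$.*

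*Proof.* We treat $N=N_+$ and $n=n_+$. For the other sign, exchange $x^1-x^0$ and $x^1+x^0$.

We have $EN(a)T(y)\eta=T(n(a)y)EN(a)\eta$, and $n(a)y$ is polynomial in $a$. So we may translate $K$ and assume $K\subset\{x^1-x^0>0\}$.

Fix $L>0$. For $a\in[-L,L]$, the vectors $N(a)\eta$ lie in a single space $H(K_1)$. Let $G(a,s)$ be the entire extension in $s$ of $ED(s)N(a)\eta$. By Lemma 3, $G$ is jointly continuous. Its coefficients $c_\nu(s)$ with respect to $a$ are entire, and

$$\|c_\nu(s)\|\le C_0\|\eta\|\qquad(|s-i\pi/2|\le2).$$

Let $R>1$. The map $n(a)$ preserves $x^1-x^0$ and fixes $\ell=(1,1,0,\dots)$. Hence, for a large positive multiple $x$ of $\ell$, we have $n(a)K+x\subset W$ for all real $|a|\le LR$. Also $T(x)$ commutes with $N(a)$. For $s=\sigma+i\pi/2$, formula (3) gives

$$G(a,s)=T(-\Lambda(s)x)E\,D(\sigma)\,\Delta^{1/4}N(a)T(x)\eta.$$

Lemma 4 and (F1) now give

$$\|c_\nu(s)\|\le C_RR^{-|\nu|}\|\eta\|\qquad\text{for } s\in I=[-1,1]+i\pi/2.$$

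Let $\gamma>0$ be the harmonic measure of $I$, seen from $0$, in the slit disc $\{|s-i\pi/2|<2\}\setminus I$. It does not depend on $R$. The two-constants theorem yields

$$\|c_\nu(0)\|\le C_0^{1-\gamma}C_R^{\gamma}R^{-\gamma|\nu|}\|\eta\|.$$

Since $R$ is arbitrary, (F2) applies to $G(a,0)=EN(a)\eta$. The extensions obtained for different $L$ agree. ∎

**Lemma 6.** *For local $\eta$, the function $EB(s)\eta$ extends to an entire function of period $4\pi i$.*

*Proof.* The vector $\eta_1=w(1)^{-1}\eta$ is local. On $[-L,L]^3$ consider

$$F(a_1,a_2,a_3)=EN_+(a_1)N_-(a_2)N_+(a_3)\eta_1.$$

As a function of one variable $a_i$, it has the form $EVN_\pm(a_i)\eta_2$. Here $\eta_2$ has norm $\|\eta\|$ and lies in a fixed $H(K_2)$. The unitary $V$ implements a Lorentz transformation from a fixed compact set. Therefore $EV=EVE'$ for a fixed larger energy projection $E'$.

Lemma 5 gives the hypothesis of (F1) for each $i$ and every $R$. By (F2), and since $L$ is arbitrary, $F$ extends from $\mathbb R^3$ to an entire function. Finally,

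$$EB(s)\eta=F(e^{s/2},-e^{-s/2},e^{s/2}).\qquad∎$$

*Proof of Proposition 2.* The group $B$ preserves $H(W)$, so it commutes with $D$. Write $B(s)D(-s)=e^{isk}$ with $k$ self-adjoint. By (1), this group commutes with the translations, and hence with $E$.

Let $Q$ be a spectral projection of $k$ for a bounded interval, and let $\eta$ be local. Then

$$QEB(s)\eta=e^{isk}QED(s)\eta.$$

This identity persists for the entire extensions. At $s=4\pi i$, Lemmas 3 and 6 give $QE\eta=e^{-4\pi k}QE\eta$.

Local vectors are total and $E$ can be increased to $1$, so $e^{-4\pi k}Q=Q$. Thus $kQ=0$ for every $Q$, and $k=0$. This proves Proposition 2 and Theorem A. ∎

## 3. Proof of Theorem B

The net is a free net with two one-particle sectors driven by the same test functions. The first sector averages a matrix version of Yngvason's examples [Yn] over all Lorentz frames, producing an infinite-component field in the spirit of [OT]. It destroys duality and PCT. The second sector is a Kaluza–Klein field. It controls the first locally and gives nuclearity.

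Auxiliary notation from Section 2 is not retained.

### 3.1 Construction

Let $\mathbb H=\{u\in\mathbb R^4:u\cdot u=1,\ u^0>0\}$ be hyperbolic 3-space. The spectrum of $-\Delta_{\mathbb H}$ is $[1,\infty)$, and its heat kernel at distance $r$ is

$$p_t(r)=(4\pi t)^{-3/2}\,e^{-t}\,\frac r{\sinh r}\,e^{-r^2/4t}.$$

On $X=\mathbb H\times\mathbb R^2$, with points $\xi=(v,\rho,y)$, put

$$M^2=-\Delta_{\mathbb H}-\partial_\rho^2-\partial_y^2+\cosh4\rho.$$

Let $\lambda_n$ and $\psi_n$ be the eigenvalues and real normalized eigenfunctions of $-\partial_\rho^2+\cosh4\rho$, with $\psi_0>0$. Comparison with the harmonic oscillator gives $\lambda_n\ge n+1$. Also $\int\cosh(4\rho)\psi_n^2\,d\rho\le\lambda_n$.

Set $m^2=1+\lambda_0$. Then $M\ge m>1$. Because of the free variable $y$, the operator $M$ has no eigenvalues.

For $u\in\mathbb H$ and $r=\operatorname{dist}(u,v)$, define

$$\chi_u(\xi)=\psi_0(\rho)\,\frac{\operatorname{Re}\big[(r+iy)e^{-(r+iy)^2}\big]}{\sinh r}.$$

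The numerator is harmonic in $(r,y)$ and odd in $r$. For radial functions, $\Delta_{\mathbb H}(f/\sinh r)=(f''-f)/\sinh r$. Hence $\chi_u$ is smooth and solves the differential equation $M^2\chi_u=m^2\chi_u$.

Let $\Gamma_m$ be the positive mass shell, with measure $d\mu=d^3p/2p^0$. Put

$$A=\begin{pmatrix}0&0&3\\1&0&0\\0&2&0\end{pmatrix},\qquad d(p,u)=A+i\,p\cdot u.$$

Since $A^3=6$, the matrix $A$ has no eigenvalue on the imaginary axis. Consequently

$$\|d\|\le C\,p\cdot u,\qquad\|d^{-1}\|\le \frac C{p\cdot u},\qquad \frac{p^0}{2u^0}\le p\cdot u\le2p^0u^0.\tag{4}$$

We regard $d(p)$ as a multiplication operator on $\mathfrak h=L^2(\mathbb H;\mathbb C^3)$.

The one-particle space is $\mathcal K=\mathcal K_0\oplus\mathcal K_1$, where

$$\mathcal K_0=L^2(\Gamma_m;\mathfrak h),\qquad\mathcal K_1=L^2(\mathbb R^3\times X;\mathbb C^3).$$

Put $\omega=(-\Delta_{\mathbb R^3}+M^2)^{1/2}$ and $\hat f(p)=\int e^{ip\cdot x}f(x)\,dx$. For $F\in C_c^\infty(\mathbb R^4\times X;\mathbb R^3)$, define $LF=L_0F\oplus L_1F$ by

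$$(L_0F)(p,u)=d(p,u)\int_X\chi_u(\xi)\hat F(p,\xi)\,d\xi,\qquad L_1F=(2\omega)^{-1/2}\int e^{it\omega}F(t,\cdot)\,dt.$$

For a double cone $O$, let

$$Y(O)=\{(v,\rho,y):e^{-\rho}v\in O-O,\ |y|<1\}.$$

This set is open and nonempty. Let $K(O)$ be the closure of $L\,C_c^\infty(O\times Y(O);\mathbb R^3)$. On the Bose Fock space over $\mathcal K$, with field operators $\phi(h)=a(h)+a^*(h)$, define

$$\mathcal A(O)=\{e^{i\phi(h)}:h\in K(O)\}''.$$

Let $K(W)$ be the closed real span of the $K(O)$ with $\overline O\subset W$. Let $K_0(O)$ and $K_0(W)$ be the closures of the projections of $K(O)$ and $K(W)$ to $\mathcal K_0$. A prime on a real subspace denotes its complement with respect to $\operatorname{Im}\langle\cdot,\cdot\rangle$.

**Isotony, locality and (a).** Isotony is clear. Let the Poincaré group act by

$$F(x,v,\rho,y)\mapsto F(\Lambda^{-1}(x-a),\Lambda^{-1}v,\rho,y).$$

The regions $O\times Y(O)$ transform covariantly.

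For fixed $u$, the map $L_0$ is the mass-$m$ free one-particle map composed with the real differential operator $A-u\cdot\partial$, applied to $\int\chi_uF\,d\xi$. It is therefore local. It intertwines the above action with $\Psi\mapsto e^{ip\cdot a}\Psi(\Lambda^{-1}p,\Lambda^{-1}u)$.

The operator $M$ is real and commutes with the Lorentz action on $X$. By the spectral theorem, $L_1$ is a direct integral of free one-particle maps of masses at least $m$. So it too is local and covariant, with $P^0=\omega$ and $P^2=M^2$. This proves (a).

Note that $\mathcal K_0$ is exactly the eigenspace $P^2=m^2$, both in $\mathcal K$ and in Fock space.

### 3.2 The Reeh–Schlieder property

Write $\mathcal C=C_c(\mathbb H;\mathbb R^3)$.

**Lemma 7.** *$K_0(O)$ is the closed real span of the vectors $\hat f(p)\,d(p)w$, with $f\in C_c^\infty(O;\mathbb R)$ and $w\in\mathcal C$. The same holds for wedges.*

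*Proof.* By (4), the norm of such a vector is at most $C_f\|u^0w\|$. It therefore suffices to show that the functions $u\mapsto\int\chi_uk\,d\xi$, with $k\in C_c^\infty(Y(O))$, are dense in $L^2(\mathbb H,(u^0)^2du)$.

Let $\psi/u^0\in L^2$, and suppose $\Psi(\xi)=\int\psi(u)\chi_u(\xi)\,du$ vanishes on $Y(O)$. The function $\Psi$ solves $M^2\Psi=m^2\Psi$, an elliptic equation with analytic coefficients. So it is real analytic and vanishes everywhere.

Setting $y=0$ gives $p_{1/4}*\psi=0$. By the semigroup law, $p_t*\psi=0$ for $t\ge1/4$. By analyticity in $t$, this holds for all $t>0$. The Gaussian decay of $p_t$ justifies both steps. Letting $t\to0$ gives $\psi=0$.

For wedges, use a partition of unity. ∎

*Proof of (b).* By the standard criterion for Weyl algebras, it suffices to show that $K(O)$ has dense complex span. Let $\Psi_0\oplus\Psi_1$ be orthogonal to $K(O)$, and choose $O_1$ with $\overline{O_1}\subset O$.

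This vector is orthogonal to $T(x)K(O_1)$ for small $x$, and hence for all $x$ by the spectrum condition. So it is orthogonal to $b(P)K(O_1)$ for every bounded Borel function $b$. The projection onto $P^2=m^2$ separates the two sectors, and Lemma 7 gives $\Psi_0=0$.

Next, $\Psi_1$ is orthogonal to $L_1(f\otimes e^{-M}k)$ for all $f\in C_c^\infty(\mathbb R^4)$ and all test functions $k$ supported in $Y(O_1)$. The vectors $e^{-M}k$ are total in $L^2(X;\mathbb C^3)$. Indeed, if $\psi$ is orthogonal to them, then $e^{-M}\psi$ vanishes on $Y(O_1)$. But $e^{-tM}\psi$ solves an analytic elliptic equation on $(0,\infty)\times X$, so $e^{-M}\psi=0$ and $\psi=0$. Hence $\Psi_1=0$. ∎

### 3.3 Nuclearity and the split property

Choose a real even integrable function $\check g$, supported in $[-1,1]$, whose transform $g(\lambda)=\int\check g(t)e^{it\lambda}dt$ satisfies $g(\lambda)\asymp(1+|\lambda|)^{-7}$. For example, convolve $(1+\lambda^2)^{-7/2}$ with $|\hat k|^2$, where $k\ne0$ is real, smooth and supported in $[-\frac12,\frac12]$.

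Then $g(P^0)K(O)\subset K(O^+)$ for any double cone $O^+\supset O+[-1,1]e_0$.

**Lemma 8.** *For every $O$, the real-linear operator $g(P^0)^2|_{K(O)}$ is Hilbert–Schmidt.*

*Proof.* For $F$ supported in $O\times Y(O)$, introduce the real Cauchy data

$$a=\int\cos(t\omega)F(t)\,dt,\qquad b=\int\omega^{-1}\sin(t\omega)F(t)\,dt.$$

They are smooth, and compactly supported by finite propagation speed. We have

$$L_1F=(2\omega)^{-1/2}(a+i\omega b),\qquad (L_0F)(p,u)=d(p,u)\int e^{-i\mathbf p\cdot\mathbf x}\chi_u(\xi)\,(a+ip^0b)\,d\mathbf x\,d\xi.\tag{5}$$

The second formula follows by integration by parts, since $e^{-i\mathbf p\cdot\mathbf x}\chi_u$ solves $\omega^2e=(p^0)^2e$. Write (5) as $LF=\mathcal R(a,b)$.

Convolving $F$ in time with $\check g$ gives $g(P^0)LF=\mathcal R(g(\omega)a,g(\omega)b)$. Since $2\|L_1F\|^2=\|\omega^{-1/2}a\|^2+\|\omega^{1/2}b\|^2$, the new data have $L^2$ norm at most $C\|LF\|$. By finite propagation speed they are supported in

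$$\Sigma=\{|\mathbf x|\le R,\ |y|\le R,\ v^0\le Re^\rho\},$$

where $R$ depends only on $O$. It remains to prove that $(P^0)^{-7}\mathcal R$ is Hilbert–Schmidt on $L^2(\Sigma;\mathbb R^3)^2$. We use $\operatorname{vol}\{v\in\mathbb H:v^0\le\tau\}\le C\tau^2$.

*Sector 1.* The heat kernel of $\omega^2$ is a product, so

$$\operatorname{Tr}(1_\Sigma e^{-t\omega^2}1_\Sigma)\le Ct^{-7/2}e^{-t}\sum_ne^{-t\lambda_n}\int e^{2\rho}\psi_n^2\,d\rho\le C't^{-11/2}e^{-t}.$$

Integrating against $t^{s-1}dt$ shows that $\omega^{-s}1_\Sigma$ is Hilbert–Schmidt for $s>11/2$. This covers the required values $s=7\pm\frac12$.

*Sector 0.* Since $u^0\le e^rv^0$, Gaussian decay gives

$$\int(u^0)^2\chi_u(\xi)^2\,du\le C(v^0)^2\psi_0(\rho)^2\qquad(|y|\le R).$$

By (4), the squared $L^2$ norm of the integral kernel is therefore at most

$$C\int(p^0)^{-10}\,d\mu(p)\int e^{4\rho}\psi_0(\rho)^2\,d\rho<\infty.\qquad∎$$

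*Proof of (c).* Apply Lemma 8 to $O$ and to $(O^+)^+$. It follows that $g(P^0)^4|_{K(O)}$ is trace class. The singular values $s_k$ of $e^{-\beta P^0}|_{K(O)}$ therefore satisfy

$$s_k\le e^{-\beta},\qquad\sum_ks_k\le C\sup_{\lambda\ge1}\lambda^{28}e^{-\beta\lambda}\le C'\beta^{-28}e^{-\beta/2}.$$

We use the following theorem [BuW, BJ], as stated in [LS, §3.1]. Let $\Gamma$ be a conjugation commuting with $e^{-\beta P^0}$. Let $E_\pm$ project onto $\Gamma$-invariant complex subspaces $\mathcal L_\pm$. Suppose $e^{-\beta P^0}E_\pm$ are trace class with norm less than 1. Then, on the Weyl algebra of $(1+\Gamma)\mathcal L_++(1-\Gamma)\mathcal L_-$, the map $Q\mapsto e^{-\beta P^0}Q\Omega$ has nuclear norm at most

$$\prod_\pm\det\big(1-|e^{-\beta P^0}E_\pm|\big)^{-2}.$$

Apply this to the doubled space $K(O)\oplus\overline{K(O)}\subset\mathcal K\oplus\overline{\mathcal K}$, where the bar denotes the conjugate space and $\Gamma$ exchanges the summands. Then $\mathcal L_+$ and $\mathcal L_-$ are the abstract complexifications of $K(O)$ and $iK(O)$. Both operators $e^{-\beta P^0}E_\pm$ thus have singular values $s_k$.

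Restricting to $\mathcal A(O)\otimes1$, the logarithm of the nuclear norm is at most

$$-4\sum_k\log(1-s_k)\le\frac{4C'\beta^{-28}e^{-\beta/2}}{1-e^{-\beta}}\le4C'\beta^{-29}.$$

By [BDF], nuclearity bounds of the form $\exp(C_O\beta^{-n})$ imply the split property for all $\overline{O_1}\subset O_2$. ∎

### 3.4 Failure of wedge duality

**Lemma 9.** *Let $\gamma\in L^\infty(\Gamma_m)$. Suppose that $\int\overline{\hat f_2}\,\hat f_1\,\gamma\,d\mu$ is real for every wedge $W$ and all real $f_1\in C_c^\infty(W)$, $f_2\in C_c^\infty(W')$. Then $\gamma$ is constant almost everywhere.*

*Proof.* The Klein–Gordon solution $\operatorname{Im}\int\gamma(p)e^{ip\cdot x}d\mu(p)$ vanishes for spacelike $x$. Its Cauchy data at $x^0=0$ are therefore supported at the origin. Hence

$$\frac{\gamma(\mathbf p)-\overline{\gamma(-\mathbf p)}}{p^0}\qquad\text{and}\qquad\gamma(\mathbf p)+\overline{\gamma(-\mathbf p)}$$

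are polynomials. The first tends to zero at infinity, so it vanishes. The second is bounded, so it is constant. ∎

Lemma 7 and locality of the scalar free field give

$$\hat f\,(d^*)^{-1}w\in K_0(W)'\qquad\text{for } f\in C_c^\infty(W';\mathbb R),\ w\in\mathcal C.\tag{6}$$

Regarded as elements of $\mathcal K$, these vectors lie in $K(W)'$.

*Proof of (d).* Suppose wedge duality holds for one wedge, and hence by covariance for all. Then $\mathcal A(W)'$ and $\mathcal A(W')'$ commute. So scalar products between $K(W)'$ and $K(W')'$ are real.

By (6) and Lemma 9, the function $\|(d(p)^*)^{-1}w\|^2$ is constant. For $w\ne0$ it is positive, and by (4) it tends to zero as $p^0\to\infty$. This is a contradiction. ∎

### 3.5 Absence of a PCT operator

*Proof of (e).* Suppose $\Theta$ exists. After multiplication by a phase, it fixes $\Omega$. It commutes with the spectral projections of $P$, so it restricts to an antiunitary $\theta$ on $\mathcal K_0$.

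The one-particle projection of $\overline{\mathcal A(W)_{\rm sa}\Omega}$ is $K(W)$. Indeed, it contains $K(W)$ and has real scalar products with $K(W)'$. Hence $\theta K_0(W)=K_0(-W)$.

Let $\kappa$ be pointwise complex conjugation. Then $\theta\kappa$ is a decomposable unitary, with fibres $S(p)$ acting on $\mathfrak h$. Write $\bar d=\kappa d\kappa$.

*Step 1: reduction to one fibre.* Let $f\in C_c^\infty(W;\mathbb R)$ and $w,w'\in\mathcal C$. Applying $\theta$ to $\overline{\hat f}\,d\,w'\in K_0(-W)$ gives $\hat f\,S\bar d\,w'\in K_0(W)$. The function

$$\gamma(p)=\langle w,\,d(p)^{-1}S(p)\bar d(p)w'\rangle$$

is bounded by (4). By (6) and Lemma 9, it is constant.

Use countable dense families of $w$ and $w'$. It follows that, outside one null set, $d(p)^{-1}S(p)\bar d(p)$ is independent of $p$ on $C_c(\mathbb H;\mathbb C^3)$.

Fix $q$ outside that null set and put $\delta=d(q)$. Since $q\cdot u\asymp u^0$, the operators $c(p)=d(p)\delta^{-1}$ are bounded and norm continuous in $p$. We obtain

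$$S(p)\,\bar c(p)=c(p)S(q).$$

As $S(p)$ is unitary, the antiunitary $\vartheta=S(q)\kappa$ commutes with $c(p)^*c(p)$ for almost all $p$, and hence for all $p$. Explicitly,

$$c(p)^*c(p)=\big[A^{\mathsf T}A+(p\cdot u)B+(p\cdot u)^2\big],$$

where $B=i(A^{\mathsf T}-A)$ and $[Z]$ abbreviates $(\delta^*)^{-1}Z\delta^{-1}$.

*Step 2: an algebraic obstruction.* Let $n=e_0\pm e_k$ and $n'=e_0\mp e_k$, with $k=1,2,3$. Insert $p=\frac m2(e^sn+e^{-s}n')$ and compare powers of $e^s$. We find that $\vartheta$ commutes with

$$[(n\cdot u)^2],\qquad[(n\cdot u)B],\qquad\big[A^{\mathsf T}A+\tfrac{m^2}2(n\cdot u)(n'\cdot u)\big].$$

Let $\sigma=\sum_n(n\cdot u)^2$, summed over the six choices of $n$. Since $\sigma\asymp(u^0)^2$, the operator $[\sigma]$ has a bounded inverse, and

$$[\sigma]^{-1}[Z]=\sigma^{-1}\delta Z\delta^{-1}.$$

Thus $\vartheta$ commutes with the six functions $(n\cdot u)^2/\sigma$. These separate the points of $\mathbb H$, so $\vartheta$ commutes with every real bounded Borel function of $u$.

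Let $\mathbf 1_Q$ be the indicator of a ball in $\mathbb H$. It follows that $\vartheta$ commutes with $\mathbf 1_Q\,\delta Z\delta^{-1}$ for $Z=B$ and $Z=A^{\mathsf T}A$. The same then holds for every $Z$ in the real unital algebra generated by these two matrices.

Since $A^{\mathsf T}A=\operatorname{diag}(1,4,9)$, this algebra contains the coordinate projections $\Pi_1,\Pi_2,\Pi_3$. It also contains

$$\Pi_1B\Pi_2B\Pi_3B\Pi_1=-6i\,\Pi_1.$$

So the antiunitary $\vartheta$ commutes both with the nonzero operator $\mathbf 1_Q\,\delta\Pi_1\delta^{-1}$ and with $i$ times that operator. This is impossible, and Theorem B is proved. ∎
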